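# Subalgebras normalized by a higher rank lattice: rigidity without a trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alekseev and Brugger proved a dichotomy, crossed product or finite index, for subfactors of a finite factor that are normalized by a higher rank lattice. We extend it to arbitrary von Neumann subalgebras of factors of any type. A stationary state replaces the trace, and no conditional expectation is assumed. We deduce the Amrutam–Hartman conjecture: every $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$ has the form $L^\infty(G/Q)\rtimes\Lambda$. We also classify the stationary random subalgebras of $L\Gamma$ and the invariant C\*-subalgebras of $C^*_r(\Gamma)$.

## 1. Introduction

Throughout, $G$ is a connected semisimple real Lie group with trivial center, all of whose simple factors have real rank at least two, and $\Gamma<G$ is an irreducible lattice. Let $P$ be a minimal parabolic subgroup. Let $\nu$ be the probability measure on $B=G/P$ invariant under a fixed maximal compact subgroup. By Furstenberg [Fu], there is a fully supported probability measure $\mu$ on $\Gamma$ whose Poisson boundary is $(B,\nu)$. Fix such a $\mu$.

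A state $\varphi$ is *stationary* for an action $\alpha$ of $\Gamma$ if $\sum_g\mu(g)\,\varphi\circ\alpha_g^{-1}=\varphi$. Invariant states are stationary. An action is *ergodic* if it fixes only the scalars. All subalgebras are unital.

### Known results

1. Alekseev and Brugger [AB] take $G$ simple. Let $M$ be a finite factor generated by a subfactor $N$ and a representation $u:\Gamma\to U(M)$ normalizing $N$, with $\operatorname{Ad}u$ ergodic on $M$. They prove that $M=N\rtimes\Gamma$ or $[M:N]<\infty$.

2. Kalantar and Panagopoulos [KP] prove that every invariant von Neumann subalgebra of $L\Gamma$ is $L\Lambda$ with $\Lambda\lhd\Gamma$. For invariant C\*-subalgebras of $C_r^*(\Gamma)$ they prove a co-finiteness theorem. They classify those which are ranges of equivariant conditional expectations, and leave the general case open.

3. Amrutam and Hartman [AH] conjectured that every invariant von Neumann subalgebra $N\subset L^\infty(G/P)\rtimes\Gamma$ is $L^\infty(G/Q)\rtimes\Lambda$. They proved this when $L^\infty(G/Q)\subset N\subset L^\infty(G/Q)\rtimes\Gamma$. The case $N\supset L\Gamma$ is due to Boutonnet and Houdayer [BH2]. The best result we know is Zhou's [Zh], which proves the conjecture when $N$ has nontrivial intersection with $L\Gamma$ or with $L^\infty(G/P)$.

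4. Amrutam, Glasner, Hartman and Jiang [AGHJ] prove that invariant random subalgebras come from invariant random subgroups for several classes of groups. These include mixed identity-free groups and split higher rank $S$-arithmetic groups.

### New results

**Theorem A.** *Let $M$ be a factor, $u:\Gamma\to U(M)$ a homomorphism and $\alpha=\operatorname{Ad}u$. Let $N\subset M$ be an $\alpha$-invariant von Neumann subalgebra with $M=(N\cup u(\Gamma))''$. Suppose that $M$ has a faithful normal stationary state $\varphi$, and represent $M$ on $L^2(M,\varphi)$. Exactly one of the following holds.*

*(i) $\varphi(au_s)=0$ for all $a\in N$ and $s\neq1$, and $M=N\rtimes\Gamma$ with canonical unitaries $u_s$.*

*(ii) There is a faithful normal conditional expectation $\varepsilon:N'\to M'$ with $\varepsilon\circ\operatorname{Ad}u_s=\varepsilon$ for all $s$.*

*Suppose in addition that $\alpha$ is ergodic **or** that $\varphi$ is a trace. Then in case (ii) the inclusion has finite index: there are a $\varphi$-preserving equivariant conditional expectation $E_N:M\to N$ and $c>0$ with $E_N(x)\ge cx$ for all $x\ge0$.*

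For subfactors of finite factors, the last inequality is equivalent to finite Jones index [PP]. So the theorem of [AB] is the case where $\varphi$ is a trace, $\alpha$ is ergodic and $N$ is a factor. Theorem A drops the third hypothesis and needs only one of the first two. Examples in Section 4 show that they cannot both be dropped, and that the stationary state is needed.

**Theorem B (the Amrutam–Hartman conjecture).** *Every $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$ equals $L^\infty(G/Q)\rtimes\Lambda$ for a parabolic subgroup $P\le Q\le G$ and a normal subgroup $\Lambda\lhd\Gamma$.*

Let $\mathcal S$ be the space of von Neumann subalgebras of $L\Gamma$. Give it the topology of pointwise $\|\cdot\|_2$-convergence of the trace-preserving expectations. It is separable and metrizable, and $\Gamma$ acts on it by conjugation.

**Theorem C.** *Every stationary Borel probability measure on $\mathcal S$ is concentrated on $\mathbb C$ and the algebras $L\Lambda$ with $[\Gamma:\Lambda]<\infty$. In particular, it is invariant.*

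For our lattices, this removes the splitness and mixed identity-free hypotheses of [AGHJ] and weakens invariance to stationarity.

**Theorem D.** *Every $\Gamma$-invariant unital C\*-subalgebra of $C^*_r(\Gamma)$ equals $C_r^*(\Lambda)$ for some $\Lambda\lhd\Gamma$.*

This settles the case left open in [KP]. For hyperbolic groups, compare [AJ]. We do not settle the question in [AB] about arbitrary regular subfactors.

### Method

The last section of [AB] considers the character $s\mapsto\|E_N(u_s)\|_2^2$. In our setting neither $E_N$ nor the trace is available. We construct a substitute in the standard form of a commutant of $N$, taken over the Poisson boundary. This function is stationary, so the Boutonnet–Houdayer theorem applies to it. If it is nontrivial, we obtain an operator-valued weight $M\to N$. A second use of stationarity shows that this weight is bounded.

## 2. Tools

The Poisson transform $f\mapsto\big(g\mapsto\int f(gb)\,d\nu(b)\big)$ is an order isomorphism from $L^\infty(B)$ onto the bounded functions $h$ on $\Gamma$ with $h(g)=\sum_k\mu(k)h(gk)$. We also use the following results.

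**(F1)** $\Gamma$ is icc and has property (T). Hence it is nonamenable and has only countably many finite-dimensional irreducible unitary representations [BHV].

**(F2)** [BH1, Theorems A and C; Pe] Let $\psi$ be a normalized positive definite function on $\Gamma$ that is *stationary*, meaning $\sum_g\mu(g)\psi(g^{-1}sg)=\psi(s)$ for all $s$. Then $\psi$ is conjugation invariant, that is, a character. Every extreme character is $\delta_1$ or has a finite-dimensional GNS representation.

**(F3)** The invariant von Neumann subalgebras of $L^\infty(B)$ are the $L^\infty(G/Q)$ with $P\le Q\le G$ [Ma, IV.2.11]. The von Neumann algebras between $L\Gamma$ and $L^\infty(B)\rtimes\Gamma$ are the $L^\infty(G/Q)\rtimes\Gamma$ [BH2, Theorem B]. For $Q\ne G$, the action $\Gamma\curvearrowright G/Q$ is essentially free [BH1, Lemma 6.2].

**(F4)** (Standard form [Ha1].) Every normal positive functional $\omega$ on a von Neumann algebra $R$ is represented by a unique vector $\omega^{1/2}$ in the positive cone of $L^2(R)$, and
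$$\|\omega_1^{1/2}-\omega_2^{1/2}\|^2\le\|\omega_1-\omega_2\|.$$
There is a unitary representation $U$ of $\operatorname{Aut}(R)$ such that $U(\theta)$ implements $\theta$ and $U(\theta)\omega^{1/2}=(\omega\circ\theta^{-1})^{1/2}$. For central $r\ge0$ we have $\omega(r\,\cdot)^{1/2}=r^{1/2}\omega^{1/2}$.

**(F5)** (Duality [Ha2, Co]; see [St, §12.11].) Let $N\subset M\subset B(\mathcal K)$ be von Neumann algebras and $\varepsilon:N'\to M'$ a faithful normal conditional expectation. There is a unique normal faithful semifinite operator-valued weight $T$ from $M$ to $N$ such that the spatial derivatives satisfy
$$\frac{d(\chi\circ T)}{d\chi'}=\frac{d\chi}{d(\chi'\circ\varepsilon)}$$
for all normal faithful semifinite weights $\chi$ on $N$ and $\chi'$ on $M'$. By uniqueness, the assignment $\varepsilon\mapsto T$ commutes with conjugation by unitaries of $\mathcal K$ normalizing both $N$ and $M$.

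**Lemma 1.** *If $\psi\ne\delta_1$ is a stationary normalized positive definite function, its GNS representation has a nonzero finite-dimensional subrepresentation.*

*Proof.* By (F1), (F2) and Choquet's theorem, $\psi$ is a countable convex combination of $\delta_1$ and finite-dimensional characters. One of the latter has positive weight, and its GNS representation embeds in that of $\psi$. ∎

Put $\lambda_n=\frac1n\sum_{k=1}^n\mu^{*k}$. The next lemma is a standard variant of the Kovács–Szűcs theorem [KS].

**Lemma 2.** *Let $\beta$ be an action of $\Gamma$ on a von Neumann algebra $R$ with a faithful normal stationary state $\theta$. Then $\sum_g\lambda_n(g)\beta_g^{-1}$ converges pointwise $\sigma$-strongly to a $\theta$-preserving faithful normal conditional expectation $\varepsilon:R\to R^\Gamma$. If $\theta$ is invariant, then $\varepsilon\circ\beta_s=\varepsilon$ for all $s$.*

*Proof.* The normal unital completely positive (ucp) map $\Pi=\sum_g\mu(g)\beta_g^{-1}$ preserves $\theta$, so it is a contraction on $L^2(R,\theta)$. By the mean ergodic theorem, the Cesàro averages of $\Pi^k(x)$ converge in $L^2$. Being bounded, they converge $\sigma$-strongly to a $\Pi$-fixed element $\varepsilon(x)$.

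If $\Pi y=y$, then
$$\sum_g\mu(g)\|\beta_g^{-1}(y)-y\|_\theta^2=\theta(\Pi(y^*y))-\theta(y^*y)=0,$$
so $y\in R^\Gamma$. Thus $\varepsilon$ is a $\theta$-preserving conditional expectation onto $R^\Gamma$, and is therefore faithful and normal. Such an expectation is unique, which gives the last claim. ∎

## 3. The character of a normalized subalgebra

**Proposition 3.** *Let $M\subset B(\mathcal K)$ be a von Neumann algebra, $u:\Gamma\to U(M)$ a homomorphism and $\alpha=\operatorname{Ad}u$. Let $N\subset M$ be an invariant von Neumann subalgebra and $\varphi$ a stationary state on $M$. If $\varphi(au_s)\neq0$ for some $a\in N$ and $s\ne1$, then $N'$ has a normal $\operatorname{Ad}u$-invariant state.*

*Proof.* **Step 1: a representation over the boundary.** For $x\in M$, the function $g\mapsto\varphi(\alpha_g^{-1}(x))$ is harmonic. It is therefore the Poisson transform of a unique $\Phi(x)\in L^\infty(B)$. The map $\Phi$ is unital, positive and equivariant, and $\nu\circ\Phi=\varphi$. It is completely positive because $L^\infty(B)$ is abelian.

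Let $\mathcal H$ be its Stinespring space, the separated completion of $M\odot L^2(B)$ for
$$\langle x\otimes f,\,y\otimes f'\rangle=\int\Phi(y^*x)f\overline{f'}\,d\nu .$$
Put $\xi=1\otimes1$. The algebra $M$ acts on the first leg by a representation $\pi$, and $\langle\pi(x)\xi,\xi\rangle=\varphi(x)$. Since $L^\infty(B)$ commutes with $\Phi(M)$, it acts normally on the second leg. Call its image $D$. Then $D$ commutes with $\pi(M)$.

Let $r_g=d(g\nu)/d\nu$. Stationarity of $\nu$ gives
$$\sum_g\mu(g)r_g=1. \tag{1}$$
In particular each $r_g$ is bounded, and we view it in $D$. By equivariance of $\Phi$, the formula
$$V_g(x\otimes f)=\alpha_g(x)\otimes r_g^{1/2}f(g^{-1}\,\cdot)$$
defines a unitary representation of $\Gamma$. It satisfies
$$V_g\pi(x)V_g^*=\pi(\alpha_g(x)),\qquad V_gDV_g^*=D,\qquad V_g\xi=r_g^{1/2}\xi .$$

**Step 2: a stationary positive definite function.** Let $R=(\pi(N)\cup D)'$. Its center contains $D$. Both $\beta_s=\operatorname{Ad}\pi(u_s)$ and $\gamma_g=\operatorname{Ad}V_g$ preserve $R$. Each $\beta_s$ fixes $D$ pointwise, and $\gamma_g^{-1}\beta_s\gamma_g=\beta_{g^{-1}sg}$.

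Let $\omega$ be the vector state of $\xi$ on $R$, let $\eta=\omega^{1/2}\in L^2(R)$, and define
$$\psi(s)=\langle U(\beta_s)\eta,\eta\rangle .$$
This is a normalized positive definite function on $\Gamma$. We have $\omega\circ\gamma_g^{-1}=\omega(r_g\,\cdot)$, so $U(\gamma_g)\eta=r_g^{1/2}\eta$ by (F4). Since $U(\beta_s)$ commutes with $r_g$,
$$\psi(g^{-1}sg)=\langle U(\beta_s)U(\gamma_g)\eta,\,U(\gamma_g)\eta\rangle=\langle r_gU(\beta_s)\eta,\eta\rangle .$$
By (1), $\psi$ is stationary.

**Step 3: $\psi\neq\delta_1$.** Suppose $\psi(s)=0$. By (F4), $\|\omega-\omega\circ\beta_s^{-1}\|=2$, so these two states have orthogonal supports. They are the vector states of $\xi$ and $\pi(u_s)\xi$. Their supports are the projections onto $\overline{R'\xi}$ and $\overline{R'\pi(u_s)\xi}$. Since $\pi(N)\subset R'$, we get
$$\varphi(au_s)=\langle\pi(u_s)\xi,\pi(a^*)\xi\rangle=0\qquad(a\in N).$$
The hypothesis therefore gives $\psi\ne\delta_1$.

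By Lemma 1, $U\circ\beta$ has a nonzero finite-dimensional subrepresentation. Averaging the vector states of an orthonormal basis of it gives a $\beta$-invariant state $\theta_0$ on $R$.

**Step 4: return to $\mathcal K$.** Average $x\mapsto wxw^*$ over $w\in U(D)$, using an invariant mean on this abelian group. This gives a ucp map $F:\pi(N)'\to R$. It commutes with $\operatorname{Ad}\pi(u_s)$, because $\pi(u_s)$ commutes with $D$.

By Arveson's theorem, $\pi$ extends to a ucp map $\Psi:B(\mathcal K)\to B(\mathcal H)$. Its multiplicative domain contains $M$, so it maps $N'$ equivariantly into $\pi(N)'$. Hence $\theta_0\circ F\circ\Psi$ is an invariant state on $N'$.

We finish as in the property (T) half of [KP]. Normal states are weak\* dense among all states. Day's convexity argument then gives normal states $\theta_i$ on $N'$ with $\|\theta_i\circ\operatorname{Ad}u_s-\theta_i\|\to0$ for every $s$. By (F4), the vectors $\theta_i^{1/2}$ are almost invariant. Property (T) gives an invariant unit vector in $L^2(N')$, and its vector state is normal and invariant. ∎

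## 4. Proof of Theorem A

Let $\mathcal K=L^2(M,\varphi)$, with cyclic and separating vector $\xi$.

**The dichotomy.** Suppose first that $\varphi(Nu_s)=0$ for all $s\ne1$. The subspaces $\mathcal K_s=u_s\overline{N\xi}$ are then pairwise orthogonal. They span $\mathcal K$, because the span of $Nu(\Gamma)$ is a weakly dense $*$-subalgebra of $M$.

Identify $\mathcal K_1\otimes\ell^2\Gamma$ with $\mathcal K$ by $\zeta\otimes\delta_s\mapsto u_s\zeta$. Then $u_g$ acts by left translation, and $a\in N$ acts on the $s$-th summand by $\alpha_s^{-1}(a)$. The representation of $N$ on $\mathcal K_1$ is faithful and normal. So $M=N\rtimes\Gamma$, and (i) holds.

In this case the projections onto the $\mathcal K_s$ lie in $N'$, sum to $1$, and are permuted transitively by $\Gamma$. There are infinitely many of them, so (ii) fails.

Suppose now that $\varphi(Nu_s)\ne0$ for some $s\neq1$. By Proposition 3, $N'$ has normal invariant states. Their supports lie in $N'\cap u(\Gamma)'=M'$. The set of these states is stable under conjugation by $U(M')$, and $M'$ is a factor. So the supremum of their supports is $1$.

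Since $M'$ is countably decomposable, countably many of these supports already have supremum $1$. A convex combination of the corresponding states is a faithful normal invariant state on $N'$. Lemma 2 now gives (ii), with
$$\varepsilon(y)=\lim_n\sum_g\lambda_n(g)\,u_g^*yu_g\qquad(y\in N'). \tag{2}$$

**Construction of $E_N$.** Assume (ii). If $\varphi$ is a trace, the trace-preserving expectation onto $N$ exists, and it is equivariant by uniqueness.

Suppose instead that $\alpha$ is ergodic. Let $T$ be the operator-valued weight dual to $\varepsilon$. We have $\operatorname{Ad}u_s\circ\varepsilon\circ\operatorname{Ad}u_s^*=\varepsilon$, so $T$ is equivariant by (F5). Let $\chi=\varphi\circ T$, a normal weight on $M$.

Take $x\in M_+$ with $T(x)$ bounded, and put $x_n=\sum_g\lambda_n(g)\alpha_g^{-1}(x)$. Normality and equivariance of $T$, together with stationarity of $\varphi$, give $\chi(x_n)=\chi(x)$. By Lemma 2 and ergodicity, $x_n\to\varphi(x)1$. Normal weights are $\sigma$-weakly lower semicontinuous, so
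$$\varphi(x)\chi(1)\le\chi(x)<\infty .$$
Since $T$ is semifinite, such elements $x$ span a $\sigma$-weakly dense subspace. Choosing $x\neq0$ shows that $\chi(1)<\infty$.

Thus $\chi$ is a normal functional, and $\chi(x)=\lim\chi(x_n)=\chi(1)\varphi(x)$. By density, $\chi=\chi(1)\varphi$. The element $T(1)$ of the extended positive part of $N$ is invariant, so its spectral projections are scalar. Hence $T(1)=\chi(1)1$. It follows that $E_N=T/\chi(1)$ is an equivariant $\varphi$-preserving conditional expectation.

**Finite index.** We treat both cases together. Let $e\in N'$ be the projection onto $\overline{N\xi}$, so that $ex\xi=E_N(x)\xi$. Then $z=\varepsilon(e)$ is a nonzero positive element of $M'$. For $x\in M$ put
$$\Theta_n(x)=\sum_g\lambda_n(g)\,u_g^*E_N(u_gx).$$
We have $\|\Theta_n(x)\|\le\|x\|$. By (2), $\Theta_n(x)\xi\to zx\xi=xz\xi$. Since $\xi$ is separating, $\Theta_n(1)$ converges strongly to some $h\in M$ with $h\xi=z\xi$, and $\Theta_n(x)\to xh$ strongly for every $x$.

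For $a\in N$ we have $\Theta_n(a)=\Theta_n(1)a$, so $ah=ha$. For $s\in\Gamma$, equivariance of $E_N$ and (2) give
$$\alpha_s(\Theta_n(1))\xi=u_s\Big(\sum_g\lambda_n(g)\,u_g^*(u_s^*eu_s)u_g\Big)u_s^*\xi\ \longrightarrow\ u_szu_s^*\xi=h\xi .$$
So $\alpha_s(h)=h$. Therefore $h$ is central, say $h=c1$. Since $\xi$ is separating for $M'$, also $z=c1$, and so $c>0$.

For $\zeta\in\mathcal K$, convexity gives
$$\|\Theta_n(x)\zeta\|^2\le\sum_g\lambda_n(g)\|E_N(u_gx)\zeta\|^2=\langle E_N(x^*\Theta_n(x))\zeta,\zeta\rangle .$$
In the limit, $c^2x^*x\le c\,E_N(x^*x)$. This proves Theorem A. ∎

**Two examples.**

1. Let $K$ be the profinite completion of $\Gamma$, an infinite compact metrizable group. Let $M=B(L^2K)$ and $N=L^\infty(K)$, with $u$ acting by translation. The isotypic projections have finite rank, and a suitable positive combination of them is the density of a faithful normal invariant state. There is no normal conditional expectation $M\to N$, since $N$ is diffuse. So the inclusion is neither a crossed product by $\Gamma$ nor of finite index. Hence "ergodic or tracial" cannot be omitted.

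2. Let $\Gamma=\mathrm{SL}_3(\mathbb Z)$ act on $X=\mathbb P^2(\mathbb Q)$, and take $N=\ell^\infty(X)\subset M=B(\ell^2X)$. The stabilizer of a point has infinite orbits on all other points. So $\ell^2X$ is irreducible and $\alpha$ is ergodic. The index is infinite. The $u_s$ are not the canonical unitaries of a crossed product, because stabilizers are nontrivial. Hence the stationary state cannot be omitted.

## 5. Proof of Theorem B

Let $E:L^\infty(B)\rtimes\Gamma\to L^\infty(B)$ be the canonical expectation, and let $\alpha=\operatorname{Ad}u$ for the canonical unitaries $u_s$. The state $\varphi=\nu\circ E$ is faithful, normal and stationary.

The action $\alpha$ is ergodic, by an argument of Boutonnet recorded in [KP]. Indeed, if $x$ is fixed, then $s\mapsto\nu(|E(u_s^*x)|^2)$ is summable and stationary for conjugation. If it were nonzero on $\Gamma\setminus\{1\}$, its maximum there would be attained on a finite conjugation invariant set. This is impossible since $\Gamma$ is icc. So $x\in L^\infty(B)^\Gamma=\mathbb C$.

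Let $N$ be an invariant von Neumann subalgebra, and put $M=(N\cup L\Gamma)''$. By ergodicity $M$ is a factor, so Theorem A applies.

**Case (i).** For $a\in N$ and $s\ne1$, the Poisson transform of $E(au_s)$ is
$$g\mapsto\varphi\big(\alpha_g^{-1}(a)\,u_{g^{-1}sg}\big)=0 .$$
So $E(au_s)=0$, and $N\subset L^\infty(B)$. By (F3), $N=L^\infty(G/Q)$ for some $Q$.

**Case (ii).** There is an equivariant $\varphi$-preserving expectation $E_N:M\to N$. By (F3), $M=L^\infty(G/Q)\rtimes\Gamma$ for some $Q$. If $Q=G$, then $N\subset L\Gamma$, and $N=L\Lambda$ with $\Lambda\lhd\Gamma$ by [KP], or by Theorem C for a point mass. So assume $Q\neq G$.

For $x\in M$, the functions $E(E_N(x))$ and $E(x)$ have the same Poisson transform, so they are equal. For $f\in L^\infty(G/Q)$ this gives
$$\|f\|_\varphi=\|E(E_N(f))\|_\varphi\le\|E_N(f)\|_\varphi .$$
Since $E_N$ is an orthogonal projection for this norm, $E_N(f)=f$. Thus $L^\infty(G/Q)\subset N$.

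We are now in the case treated in [AH], and we include a short argument. By freeness, $L^\infty(G/Q)$ is maximal abelian in $M$. The element $p_s=E_N(u_s)u_s^*$ commutes with it, and hence belongs to it. Since $E_N$ is idempotent, $p_s$ is a projection. Equivariance gives $\alpha_g(p_s)=p_{gsg^{-1}}$, and taking adjoints then gives $p_{s^{-1}}=p_s$. Moreover,
$$p_sp_tu_{ts}=(p_su_s)(p_{s^{-1}ts}u_{s^{-1}ts})\in N .$$
Applying $E_N$ shows that $p_sp_t\le p_{ts}$.

So $\{s:p_s(b)=1\}$ is a subgroup for almost every $b$, and $s\mapsto\nu(p_s)$ is positive definite. This function is stationary, hence conjugation invariant by (F2). Thus each $p_s$ has constant Poisson transform, and $p_s\in\{0,1\}$. The set $\Lambda=\{s:p_s=1\}$ is a normal subgroup, and $N=E_N(M)=L^\infty(G/Q)\rtimes\Lambda$. ∎

## 6. Proof of Theorem C

Call a vector in a unitary representation $\sigma$ *compact* if its orbit is precompact. The compact vectors form the closed span of the finite-dimensional subrepresentations. Vectors orthogonal to them are *weakly mixing*.

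For a coefficient $f(g)=\langle\sigma_g\xi,\zeta\rangle$, put
$$m(f)=\lim_n\sum_g\lambda_n(g)f(g)=\langle\xi^\Gamma,\zeta\rangle ,$$
where $\xi^\Gamma$ is the projection of $\xi$ onto the invariant vectors. We use three standard facts.

**(a)** The mean $m$ is conjugation invariant. The limit is uniform over all $\sigma$ and all unit vectors. Indeed, by property (T), the norm of $\sum_g\mu(g)\sigma_g$ on the complement of the invariant vectors is bounded by a constant less than $1$ that does not depend on $\sigma$.

**(b)** If $\xi$ is weakly mixing, then $m(|f|^2)=0$. If $\xi$ is compact and $m(|f|^2)=0$, then $f=0$.

**(c)** A stationary probability measure on the unit ball of a separable representation is concentrated on compact vectors. To see this, integrate the rank one operators $\langle\cdot,v\rangle v$, where $v$ is the weakly mixing component. The result is a stationary Hilbert–Schmidt operator. It is invariant by strict convexity, and hence zero by weak mixing.

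Let $M=L\Gamma$ with trace $\tau$, and let $\rho$ be a stationary measure on $\mathcal S$. Write $sN=u_sNu_s^*$. Since $\Gamma$ is icc, the only compact vectors for conjugation on $L^2(M)$ are the scalars.

**Step 1: averaging the Jones projection.** For $N\in\mathcal S$, let $e$ be its Jones projection. Let $M_1=\langle M,e\rangle$ be the basic construction, with trace $\operatorname{Tr}(xey)=\tau(xy)$. The function
$$\psi_N(g)=\|E_N(u_g)\|_2^2=\operatorname{Tr}(u_geu_g^*e)$$
is positive definite with values in $[0,1]$. By (a), $c_N=m(\psi_N)$ is a continuous invariant function of $N$.

The bounded sequence $\sum_g\lambda_n(g)u_geu_g^*$ converges in $L^2(M_1,\operatorname{Tr})$, and so strongly, to some $z_N\in M'\cap M_1$. Consider
$$z_N\hat1=\lim_n\sum_g\lambda_n(g)\,u_gE_N(u_g^*)\in L^2(M).$$
This vector depends in a Borel way on $N$. Its inner product with $x\in M$ is the mean of the coefficient $g\mapsto\operatorname{Tr}(u_geu_g^*\,ex^*)$. Conjugation invariance of $m$ shows that $N\mapsto z_N\hat1$ is equivariant. By (c), $z_N\hat1$ is a scalar for almost every $N$. Since $\hat1$ is separating for $M'$,
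$$z_N=c_N1\quad\text{for almost every }N. \tag{3}$$

Suppose the invariant set $\{c_N=0\}$ has positive measure. The average $\psi$ of $\psi_N$ over this set is stationary, and $m(\psi^2)\le m(\psi)=0$. By (b) and Lemma 1, $\psi=\delta_1$. Hence $N=\mathbb C$ almost everywhere on this set.

**Step 2: an invariant kernel.** For $N_1,N_2\in\mathcal S$, the function
$$g\mapsto\langle E_{N_1}(u_g),E_{N_2}(u_g)\rangle=\tau\big(u_g^*\,E_{N_2}E_{N_1}(u_g)\big)$$
is normalized and positive definite, because $E_{N_2}E_{N_1}$ is ucp. Let $k(N_1,N_2)$ be its mean. By (a), $k$ is invariant and is a uniform limit of continuous positive definite kernels on $\mathcal S$.

So $k(N_1,N_2)=\langle[N_1],[N_2]\rangle$ for a continuous equivariant map $N\mapsto[N]$ into the unit ball of a separable unitary representation. By (c), $[N]$ is compact for almost every $N$.

Fix $N$ such that $c=c_N>0$, (3) holds, and $[N]$ is compact. It remains to show that $N=L\Lambda$ with $\Lambda$ of finite index.

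**Step 3: $e$ is a compact vector.** Since $c1=z_N\in L^2(M_1,\operatorname{Tr})$, the trace $\operatorname{Tr}$ is finite, and $\operatorname{Tr}(z_N)=\operatorname{Tr}(e)=1$. So $\tau_1=c\operatorname{Tr}$ is a tracial state on $M_1$. It extends $\tau$ because $M$ is a factor. The $\tau_1$-preserving expectation $E_M:M_1\to M$ satisfies $E_M(e)=c1$.

Let $q$ be the projection of $L^2(M_1,\tau_1)$ onto $L^2(M)$. Let $M_2=\langle M_1,q\rangle$, with trace $\operatorname{Tr}_2(xqy)=\tau_1(xy)$. Evaluating on the vectors $xey$, with $x,y\in M$, gives $eqe=ce$. Hence $\operatorname{Tr}_2(e)=1$. By (3) and lower semicontinuity, $\operatorname{Tr}_2(1)\le1/c$.

Thus the $M$-bimodule $L^2(M_1)$ has finite right dimension. Taking adjoints, it has finite left dimension. Its endomorphism algebra $\mathcal T=M'\cap M_2$ is therefore finite-dimensional. Let $(T_i)$ be an orthonormal basis of $\mathcal T$ for $\operatorname{Tr}_2$.

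Let $\sigma$ be the conjugation representation of $\Gamma$ on $L^2(M_1)$, and put $e_s=\sigma_se=u_seu_s^*$. We compute in two ways the squared norm of the projection of $y=e_sqe$ onto $\mathcal T$.

First, $\operatorname{Tr}_2(Ty)=\langle Te_s,e\rangle$ for $T\in M_2$. Second, $\mathcal T$ is the space of $\operatorname{Ad}u$-invariant vectors in $L^2(M_2)$. So the squared norm is the mean over $g$ of
$$\operatorname{Tr}_2(y^*u_gyu_g^*)=\tau\big(E_M(e_su_ge_s)\,E_M(eu_g^*e)\big)=c^2\langle E_{sN}(u_g),E_N(u_g)\rangle .$$
Consequently
$$c^2k(sN,N)=\sum_i|\langle T_i\sigma_se,e\rangle|^2. \tag{4}$$

Write $e=w+v$ in $L^2(M_1)$, with $w$ compact and $v$ weakly mixing. The $T_i$ commute with $\sigma$, so
$$\langle T_i\sigma_se,e\rangle=\langle T_i\sigma_sw,w\rangle+\langle T_i\sigma_sv,v\rangle .$$
Since $[N]$ and $w$ are compact, the function
$$d(s)=c^2k(sN,N)-\sum_i|\langle T_i\sigma_sw,w\rangle|^2$$
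is a coefficient of a compact vector. By (4), $|d(s)|^2$ is bounded by a constant times $\sum_i|\langle T_i\sigma_sv,v\rangle|^2$. So (b) gives $d=0$.

Let $a,b\in\mathcal T_+$ be the densities of the vector functionals of $w$ and $v$ on $\mathcal T$. The equation $d(1)=0$ says that $\|a+b\|_2=\|a\|_2$. Since $\operatorname{Tr}_2(ab)\ge0$, this forces $b=0$. Hence $v=0$, and $e$ is compact.

**Step 4: Fourier expansion.** The compact elements of $M_1$ form a $*$-algebra $\mathcal A$, which contains every $e_s$. The equivariant map $E_M$ sends $\mathcal A$ to compact elements of $M$, that is, to scalars. So the subspaces $\mathcal Au_s$, $s\in\Gamma$, are pairwise orthogonal in $L^2(M_1)$.

For $x=\sum_sx_su_s\in N$ we have
$$0=ex-xe=\sum_sx_s(e-e_s)u_s .$$
So $x_s\ne0$ implies that $u_s$ commutes with $e$, which means $u_s\in N$. Therefore $N=L\Lambda$ with $\Lambda=\{s:u_s\in N\}$.

Finally $m(1_\Lambda)=c>0$. So $\ell^2(\Gamma/\Lambda)$ has a nonzero invariant vector, and $\Lambda$ has finite index. Thus $\rho$ is concentrated on countably many finite orbits. A stationary measure on a finite orbit is uniform, so $\rho$ is invariant. ∎

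## 7. Proof of Theorem D

Let $C\subset C_r^*(\Gamma)$ be an invariant unital C\*-subalgebra. By [KP] or Theorem C, its weak closure in $L\Gamma$ is $L\Lambda$, where $\Lambda\lhd\Gamma$ is trivial or of finite index. If $\Lambda$ is trivial, we are done. Otherwise $C\subset C_r^*(\Gamma)\cap L\Lambda=C_r^*(\Lambda)$, and $\Lambda$ is again an irreducible lattice.

Replacing $\Gamma$ by $\Lambda$, and $\mu$ by a corresponding measure on $\Lambda$, we may assume that $C$ is weakly dense in $L\Gamma$. We must show that $C=A$, where $A=C_r^*(\Gamma)$.

The canonical trace $\tau$ is the only stationary state on $A$ (see also [HK]). Indeed, by Lemma 1 any other would give a finite-dimensional representation of $A$, which contradicts nonamenability.

Represent $A$ on $\mathcal K$ by its universal representation. Fix a unit vector $\zeta\in\mathcal K$, and write $\omega_\zeta$ for its vector state. Every weak\* cluster point of the states $\sum_g\lambda_n(g)\,\omega_{u_g\zeta}|_A$ is stationary. So these states converge to $\tau$.

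Let $(S,\kappa)$ be a Kazhdan pair for $\Gamma$, with $S$ finite, and let $\delta>0$. By Kaplansky's density theorem there are unitaries $a_s\in C$ with $\sum_{s\in S}\|u_s-a_s\|_2^2<\delta^2$. By the convergence just proved, some $g\in\Gamma$ satisfies
$$\sum_{s\in S}\|(u_s-a_s)u_g\zeta\|^2<\delta^2 .$$
The vectors $a_su_g\zeta$ and $u_g\zeta$ induce the same state on the commutant $C'\subset B(\mathcal K)$. Hence
$$\big\|(\omega_{u_{sg}\zeta}-\omega_{u_g\zeta})|_{C'}\big\|\le2\delta\qquad(s\in S).$$

Let $U$ be the representation of $\Gamma$ on $L^2(C')$ that implements $\operatorname{Ad}u$ as in (F4), and let $\eta=(\omega_\zeta|_{C'})^{1/2}$. Then
$$\|U_sU_g\eta-U_g\eta\|\le\sqrt{2\delta}\qquad(s\in S).$$
So $U_g\eta$ lies within $\kappa^{-1}\sqrt{2\delta}$ of the invariant vectors. This distance does not depend on $g$. Since $\delta$ is arbitrary, $\eta$ is invariant.

Thus $\langle u_s^*yu_s\zeta,\zeta\rangle=\langle y\zeta,\zeta\rangle$ for all $y\in C'$, $s\in\Gamma$ and $\zeta\in\mathcal K$. So $C'=A'$, and $C''=A''=A^{**}$. Every bounded functional on $A$ that vanishes on $C$ is therefore zero. By Hahn–Banach, $C=A$. ∎
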